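\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmple}[thrm]{Example}
\newtheorem{rmk}[thrm]{Remark}
\newtheorem{ques}[thrm]{Question}
\newtheorem{conv}[thrm]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}

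\begin{document}

\title{A Riemann--Roch theorem for the mobility count of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Riemann--Roch problem, up to a bounded term, for positive-dimensional cycles whose class is a power of an ample divisor. On a smooth complex projective variety $X$, the largest number of general points lying on an effective cycle of class $(sH)^{c}$ is $\chi(X,sH)+O(1)$. It is exactly $\chi(X,sH)-c$ when $X$ is simply connected and $s$ is large. We also identify the optimal cycles: they are zero schemes of sections of twists of numerically flat vector bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Riemann--Roch problem asks for the dimension of the linear series $|sL|$ as a function of $s$. Zariski constructed his decomposition in order to study this problem on surfaces \cite{Zar62}. The decomposition reduces the question to positive divisors, and for an ample divisor $H$ the answer is supplied by the Hilbert polynomial $\chi(X,sH)$.

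Fulger and Lehmann \cite{FL17} extended the first half of this picture to cycles of any codimension. In their theory the size of a linear series is replaced by a count of general points, following \cite{DELV11} and \cite{Leh16}.

\begin{defn}
Let $X$ be a projective variety of dimension $n$. The \emph{mobility count} $\mc(\cZ)$ of a family $\cZ\to T$ of effective $k$-cycles on $X$ is the largest $b$ such that the $b$-fold fiber product of $\cZ$ over $T$ dominates $X^{b}$. For an integral class $\alpha\in N_k(X)$, let $\mc(\alpha)$ be the maximum of $\mc(\cZ)$ over all families of class $\alpha$. The \emph{mobility} of $\alpha$ is
\[
\mob(\alpha)=\limsup_{m\to\infty}\frac{\mc(m\alpha)}{m^{n/(n-k)}/n!}.
\]
\end{defn}

In this paper we supply the second half of the picture. In codimension at least two the cycles of a given class fill many unrelated components of a Chow variety, and no cohomology group computes $\mc$. Nevertheless, the answer is again the Hilbert polynomial, whatever the codimension.

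\begin{thrm}\label{thm:RR}
Let $X$ be a smooth complex projective variety of dimension $n$, let $H$ be an ample divisor, and let $2\le c\le n-1$. There is a constant $C$ such that for all sufficiently large integers $s$
\[
\chi(X,sH)-c\ \le\ \mc\big((sH)^{c}\big)\ \le\ \chi(X,sH)+C .
\]
If $X$ is simply connected, then $\mc((sH)^{c})=\chi(X,sH)-c$ for all sufficiently large $s$.
\end{thrm}

The formula comes from a structure theorem, which says that optimal families are linear. A vector bundle is \emph{numerically flat} if it is an iterated extension of unitary flat bundles \cite{DPS94}. On a simply connected variety such a bundle is trivial. We write $\alpha\preceq\beta$ when $\beta-\alpha$ is pseudo-effective.

\begin{thrm}\label{thm:structure}
Let $X,H,c$ be as above and set $k=n-c$. There are constants $\epsilon>0$ and $C$ such that the following holds for all sufficiently large $s$. Let $\cZ$ be a family of effective $k$-cycles of class $\alpha\preceq(sH)^{c}$ with
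\[
\mc(\cZ)\ge\chi(X,sH)-\epsilon s^{k}.
\]
Then a general member of $\cZ$ is a reduced and irreducible subvariety, and it is the zero scheme of a section of $E\otimes\cO_X(sH)$ for a numerically flat vector bundle $E$ of rank $c$. Moreover $\mc(\cZ)\le\chi(X,sH)+C$.
\end{thrm}

\noindent No assumption is made on the singularities or the components of the cycles. The exponent $k$ is optimal by Example \ref{ex:threshold}. On projective space we obtain an exact interpolation theorem.

\begin{cor}\label{cor:Pn}
Let $2\le c\le n-1$ and let $s$ be sufficiently large in terms of $n$. The least degree of an effective cycle of codimension $c$ through $\binom{s+n}{n}-c$ general points of $\PP^n_{\mathbb C}$ is $s^{c}$. The only such cycle of degree $s^c$ is the intersection of the hypersurfaces of degree $s$ through the points.
\end{cor}

\begin{rmk}
Earlier work on the mobility count concerns its leading term. Perrin \cite{Per87} studied space curves through general points and predicted that complete intersections of surfaces of equal degree are asymptotically optimal. Lehmann \cite{Leh16} found the order of growth of $\mc$, proved that $\mob(H^c)\ge H^n$, and asked whether equality holds. For curves, Lehmann and Xiao \cite{LX19} proved the reverse inequality up to a factor $n!$. The expected value $\mob(H^c)=H^n$ can be read off from the coefficient of $s^n$ in the theorems above. Theorem \ref{thm:RR} determines the coefficients of $s^{n-1},\dots,s$ as well, and so shows that the mobility count sees the Todd class of $X$.
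\end{rmk}

The proof has three parts. First we bound the sections of any torsion-free sheaf on a subvariety $Z\subset X$ in terms of the slopes of the normal sheaf. The bound is sharp to second order and uniform in $Z$. It forces a nearly optimal subvariety to have almost the same normal slopes, and almost as many equations, as a complete intersection. Next we use the syzygies of these equations to build a reflexive sheaf of rank $c$ on $X$, and we show that these sheaves form a bounded family as $s$ varies. Finally, Bogomolov's inequality shows that the sheaf is numerically flat, and a volume estimate rules out residual components.

\begin{rmk}
The closest precedent for the first part is \cite[Proposition 5.1]{Fed26}. There Fedorov bounds the sections of $\cO(m)$ on Frobenius thickenings of certain smooth subvarieties of projective space, by the function that we call $\Psi$. Step 1 in the proof of Theorem \ref{thm:sections} is a version of this count for arbitrary sheaves on singular subvarieties. Step 2, which returns from the thickening to $Z$ while keeping the second-order term, appears to be new. Letting the characteristic tend to infinity is a device familiar from \cite{Tri07}.
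\end{rmk}

\subsection{Organization}
Section \ref{sec:background} collects the facts we need about cycles and semistable sheaves. Section \ref{sec:sections} proves the estimates for sections, and Section \ref{sec:families} applies them to families with large mobility count. The reflexive sheaves are constructed in Section \ref{sec:sheaves}, and the main theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:examples} gives examples which mark the limits of the results.

\section{Background and preliminaries}\label{sec:background}

We fix a smooth complex projective variety $X$ of dimension $n$, an ample divisor $H$, and integers $k\ge1$ and $c\ge2$ with $k+c=n$. On any variety mapping to $X$, we write $\cG(t)$ for the twist of a sheaf $\cG$ by the pullback of $tH$. Put
\[
v=H^n,\qquad \kappa=\frac{K_X\cdot H^{n-1}}{v},\qquad P(t)=\frac{v}{n!}\Big(t-\frac\kappa2\Big)^n,\qquad \chi(t)=\chi(X,tH).
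\]
Thus $\chi(t)=P(t)+O(t^{n-2})$. We also fix $\ell\geq 1$ such that $\ell H$ is very ample and $\cO_X(t)$ has no higher cohomology for $t\ge\ell$. We write $t_+=\max(t,0)$, and $|u|=\sum u_i$ for a vector $u$ of non-negative integers.

\begin{conv}
Unless we say otherwise, the constants $C$, the constants implicit in $O(\cdot)$, and the meaning of ``$s$ is large'' depend only on $X$ and $H$.
\end{conv}

\subsection{Cycles}
Families of cycles are understood as in \cite[\S2.1]{FL17}. The degree $\alpha\mapsto H^k\cdot\alpha$ agrees with a norm on the pseudo-effective cone (\emph{loc.\ cit.}). The mobility count is unchanged by a dominant base change. After such a base change every family is a sum of multiples of families $\cZ_i$ with integral fibers, and then $\mc(\cZ)\le\sum\mc(\cZ_i)$ by \cite[\S4]{Leh16}.

\subsection{Slopes}
Let $Y$ be a normal projective variety of dimension $m\ge1$, polarized by a positive real multiple $D$ of an ample divisor. The slope of a Weil divisor $R$ is $\mu(R)=R\cdot D^{m-1}/D^m$, and the slope of a torsion-free sheaf $\cG$ is $\mu(c_1(\cG))/\rk\cG$. By the \emph{slopes} of $\cG$ we mean the slopes of its Harder--Narasimhan quotients, each repeated according to its rank.

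A \emph{test curve} is a smooth connected curve $\Gamma$ in the smooth locus of $Y$ which is a complete intersection of $m-1$ members of a very ample multiple $aD$. If $m=1$ then $\Gamma=Y$. We polarize $\Gamma$ by $D$. Given finitely many torsion-free sheaves in characteristic $0$, Flenner's theorem \cite[Theorem 7.1.1]{HL10} shows that their slopes are unchanged by restriction to a general test curve of large degree.

\begin{lem}\label{lem:curve}
In any characteristic, let $\cG$ be a vector bundle on an open neighborhood $Y^\circ$ of a test curve $\Gamma$, and let $\lambda_l$ be the slopes of $\cG|_\Gamma$. With $a'=(m-1)a+1/(D\cdot\Gamma)$ we have
\[
h^0(Y^\circ,\cG)\le\frac{D^m}{m!}\sum_l(\lambda_l+a')_+^m .
\]
\end{lem}

\begin{proof}
Filtering by the order of vanishing along $\Gamma$ gives
\[
h^0(Y^\circ,\cG)\le\sum_{u\in\NN^{m-1}}h^0\big(\cG|_\Gamma\otimes\cO(-|u|aD)\big)\le\sum_l\sum_{u\in\NN^{m-1}}\big((D\cdot\Gamma)(\lambda_l-a|u|)+1\big)_+ .
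\]
Now use $D\cdot\Gamma=a^{m-1}D^m$ and $\sum_u(x-|u|)_+\le(x+m-1)_+^m/m!$.
\end{proof}

\subsection{The Frobenius morphism}\label{ss:frob}
Let $F$ be the absolute Frobenius in characteristic $p$. For a bundle $\cG$ on a smooth projective curve, some pullback $F^{e*}\cG$ has strongly semistable Harder--Narasimhan quotients \cite[Theorem 2.7]{Lan04}. Its slopes divided by $p^e$ are the \emph{strong slopes} of $\cG$. They have the following properties.
\begin{itemize}
\item They majorize the ordinary slopes. By convexity, Lemma \ref{lem:curve} holds for strong slopes.
\item If $\cG$ is semistable, they differ from its slope by $O(1/p)$, with a constant depending on the rank, the genus and the degree of the polarization \cite[Corollary 2.5]{Lan04}.
\item The strong slopes of a tensor product are the pairwise sums of those of the factors \cite[Theorem 6.1]{Lan04}.
\end{itemize}
Let $T^i\cG$ be the degree $i$ part of the quotient of $\Sym\cG$ by the $p$-th powers of local sections of $\cG$. It is a quotient of $\cG^{\otimes i}$ with the same slope, so it is strongly semistable whenever $\cG$ is. Passing to a filtration, we see that if $\cG$ has strong slopes $\lambda_1,\dots,\lambda_r$, then $\bigoplus_iT^i\cG$ has strong slopes $\sum u_l\lambda_l$ for $u\in\{0,\dots,p-1\}^r$.

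On a smooth $n$-fold with \'etale coordinates $z_i$ we have
\[
F^*F_*\cO=\cO\otimes_{\cO^p}\cO=\cO[dz_1,\dots,dz_n]/(dz_1^p,\dots,dz_n^p),\qquad dz_i=1\otimes z_i-z_i\otimes1.
\]
The ideal $J=(dz_1,\dots,dz_n)$ is intrinsic and $J^i/J^{i+1}=T^i\Omega$ (see \cite{Sun08}). In particular $c_1(F_*\cO)$ is numerically $\frac12p^n(1-\frac1p)$ times the canonical class.

\subsection{Semistable sheaves}
We will use two theorems about slope semistability with respect to $H$. Let $S\subset X$ denote a surface cut out by general members of $|\ell H|$.

\begin{thrm}[Maruyama; {\cite[Theorem 4.4]{Lan04}}]\label{thm:bounded}
The semistable reflexive sheaves $G$ on $X$ of rank $c$ and slope $0$ for which $\chi(G|_S)$ is bounded below by a given constant form a bounded family.
\end{thrm}

\begin{thrm}[Bogomolov; {\cite[Theorem 2]{Sim92}}, \cite{UY86}]\label{thm:flat}
Let $E$ be a semistable reflexive sheaf on $X$ with $c_1(E)\equiv0$. Then $c_2(E)\cdot H^{n-2}\ge0$. If equality holds, $E$ is a numerically flat vector bundle.
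\end{thrm}

\section{Sections of sheaves on subvarieties}\label{sec:sections}

Let $(Y,D)$ be a polarized normal variety of dimension $m\geq 1$ and let $f:Y\to X$ be a morphism which is birational onto its image. The conormal sheaf $N^\vee$ is the kernel of $f^*\Omega_X\to\Omega_Y^{\vee\vee}$, and the normal sheaf $N$ is its dual. Let $\tau_1\le\dots\le\tau_e$ be the slopes of $N$, where $e=n-m$. We allow $e=0$. Define
\[
\Psi(t)=\frac{D^m}{m!}\int_{[0,1]^e}\Big(t-\sum u_i\tau_i\Big)_+^m\,du .
\]
If all $\tau_i$ are positive, set $M=D^m/\prod\tau_i$. Integration gives
\begin{equation}\label{eq:psi}
\Psi(t)=\frac{M}{n!}\sum_{I\subset\{1,\dots,e\}}(-1)^{|I|}\Big(t-\sum_{i\in I}\tau_i\Big)_+^n .
\end{equation}
Enlarging the cube to the positive orthant gives
\begin{equation}\label{eq:psibounds}
\Psi(t)\le \frac{M}{n!}t_+^n,\qquad 0\le\Psi''(t)\le \frac{M}{(n-2)!}t_+^{n-2}.
\end{equation}

\subsection{A second-order estimate}

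\begin{thrm}\label{thm:sections}
Suppose that all $\tau_i\ge0$ and that $\mu(f^*H)\le\eta$. There is a constant $C$, depending only on $X$, $H$ and $\eta$, such that every torsion-free sheaf $\cG$ on $Y$ with slopes $\lambda_l$ satisfies:
\begin{enumerate}
\item $h^0(Y,\cG)\le C\,D^m\sum_l(1+(\lambda_l)_+)^m$.
\item If all $\tau_i>0$, then
\[
h^0(Y,\cG)\le\sum_l\Big(\Psi\big(\lambda_l-\tfrac12\mu(f^*K_X)\big)+CM\big(1+(\lambda_l)_+\big)^{n-2}\Big).
\]
\end{enumerate}
\end{thrm}

\begin{proof}
Let $Y^\circ$ be the open set on which $Y$ is smooth, $\cG$ is locally free and $N^\vee$ is a subbundle of $f^*\Omega_X$. Its complement has codimension at least two. Choose a test curve $\Gamma\subset Y^\circ$ which preserves the slopes of $\cG$ and $N$. Spread out these data over a finitely generated ring, together with a basis of $H^0(\cG)$ and the Harder--Narasimhan filtrations on $\Gamma$. After localizing the ring we may assume that in each geometric fiber the varieties are integral, $f$ is generically an embedding with conormal bundle $N^\vee$, the sections are independent, and the slopes on $\Gamma$ are unchanged.

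We pass to a geometric fiber of large characteristic $p$ and keep the notation, omitting $f^*$. The strong slopes of $\cG$ and $N$ on $\Gamma$ are $\lambda_l+O(1/p)$ and $\tau_i+O(1/p)$. In this proof the constants in $O(\cdot)$ may depend on all of the characteristic $0$ data. Put $\cU=F_*\cO_X$. For a bundle $\cF$ on $Y^\circ$ put $h(\cF)=h^0(Y^\circ,\cF)/\rk\cF$.

\medskip
\emph{Step 1: The thickening.} We claim that every bundle $\cF$ on $Y^\circ$ satisfies
\begin{equation}\label{eq:thick}
h(\cF\otimes\cU)\le\frac1{\rk\cF}\sum_\lambda\Big(\Psi(\lambda)+O\big((1+|\lambda|)^m/p\big)\Big),
\end{equation}
where $\lambda$ runs over the strong slopes of $\cF|_\Gamma$ and the constant is independent of $\cF$.

Filter the sections $\sigma$ of $\cF\otimes\cU$ by the largest $i$ such that $F^*\sigma$ lies in $F^*\cF\otimes J^i$. The leading term of $\sigma$ is a section of $F^*\cF\otimes T^i\Omega_X$. We check that it lies in the subbundle $F^*\cF\otimes T^iN^\vee$. This can be done at a general point, in \'etale coordinates $(x,y)$ for which $Y=\{y=0\}$. Write $\sigma=\sum g_{\alpha\beta}\otimes x^\alpha y^\beta$, with all exponents less than $p$. Then
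\[
F^*\sigma=\sum_\beta\Big(\sum_\alpha (F^*g_{\alpha\beta})(x+dx)^\alpha\Big)(dy)^\beta .
\]
The monomials $x^\alpha$ are independent over the $p$-th powers in the function field of $Y$. So each inner sum is either zero or has a non-zero constant term. Hence the leading term involves only the $dy$, as asserted.

Taking leading terms is $p$-linear and injective on each graded piece. Lemma \ref{lem:curve} and \S\ref{ss:frob} now give
\[
h^0(\cF\otimes\cU)\le\sum_ih^0(F^*\cF\otimes T^iN^\vee)\le\frac{D^m}{m!}\sum_\lambda\sum_{u\in\{0,\dots,p-1\}^e}\Big(p\lambda-\sum u_i\tau_i+O(1)\Big)_+^m .
\]
After division by $\rk\cU=p^{m+e}$ we have a Riemann sum for each $\Psi(\lambda)$. This proves \eqref{eq:thick}.

\medskip
\emph{Step 2: Removing the thickening.} Fix a multiple $A$ of $H$ such that $A-n\ell H-K_X$ is ample and $(A-K_X)^n>n!$. By duality $\cU^\vee=F_*\cO((1-p)K_X)$. Serre vanishing over the base ring shows that for large $p$ and $1\le i\le n$
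\[
H^i\big(\cU^\vee(A-i\ell H)\big)=H^i\big(\cO(K_X+p(A-i\ell H-K_X))\big)=0 .
\]
Thus $\cU^\vee(A)$ is $0$-regular with respect to $\ell H$. In particular it is globally generated, and its space of sections has dimension $r\sim p^n(A-K_X)^n/n!$. The dual of the evaluation map gives an exact sequence of bundles
\begin{equation}\label{eq:W}
0\to\cU(-A)\to\cO_X^{\oplus r}\to\cW\to0 .
\end{equation}
The ratio $q=p^n/r$ tends to a limit in $(0,1)$ which depends only on $X$ and $H$. By the regularity of $\cU^\vee(A)$ and the choice of $\ell$, the bundle $\cW^\vee(t\ell)$ has no higher cohomology for $t\ge1$. So both $\cW$ and $\cW^\vee((n+1)\ell)$ are globally generated, and the strong slopes of $\cW$ on $\Gamma$ lie in $[0,(n+1)\ell\eta]$.

Tensoring \eqref{eq:W} by a bundle $\cF$ on $Y^\circ$ gives
\[
h(\cF)\le q\,h(\cF(-A)\otimes\cU)+(1-q)\,h(\cF\otimes\cW).
\]
We apply this to $\cF=\cG\otimes\cW^{\otimes i}$ for $i=0,1,2,\dots$. By Lemma \ref{lem:curve}, $h(\cG\otimes\cW^{\otimes i})$ grows at most polynomially in $i$. Therefore
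\begin{equation}\label{eq:series}
h(\cG)\le\sum_{i\ge0}q(1-q)^i\,h\big(\cG\otimes\cW^{\otimes i}(-A)\otimes\cU\big).
\end{equation}
It is convenient to write the right side as an expectation. Choose $i\ge0$ with probability $q(1-q)^i$. Then choose strong slopes $\omega_1,\dots,\omega_i$ of $\cW|_\Gamma$ independently and uniformly, and put $\xi=\omega_1+\dots+\omega_i-\mu(A)$. The absolute moments of $\xi$ of order at most $n$ are bounded in terms of $X$, $H$ and $\eta$. By \eqref{eq:thick} and \eqref{eq:series},
\[
h^0(\cG)\le\sum_l\mathbb E\,\Psi(\lambda_l+\xi)+O(1/p).
\]
Since $\Psi(t)\le D^mt_+^m/m!$, letting $p\to\infty$ proves (1).

Taking degrees in \eqref{eq:W}, we find
\[
\mathbb E\,\xi=\frac{1-q}{q}\mu(\cW)-\mu(A)=-\mu(\cU)=-\frac12\Big(1-\frac1p\Big)\mu(K_X).
\]
By \eqref{eq:psibounds} we have $\Psi(t+\zeta)\le\Psi(t)+\zeta\Psi'(t)+M\zeta^2(t_++|\zeta|)^{n-2}$. Apply this with $t=\lambda_l+\mathbb E\xi$ and $\zeta=\xi-\mathbb E\xi$. The linear term has expectation zero, and letting $p\to\infty$ proves (2).
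\end{proof}

\subsection{Volumes of linear series with base points}
For a $k$-dimensional subvariety $Z\subset X$ we always let $f:Y\to Z$ be the normalization and take $D=f^*H$. We write $\delta=H^k\cdot Z$ and $\kappa_Z=\mu(f^*K_X)$. Note that $\kappa_Z=O(1)$. For an ideal sheaf $\fa$ and a $\mathbb Q$-divisor $A$ on $X$ set
\[
\vol(\fa,A)=\limsup_{m}\frac{h^0(X,\fa^m\otimes\cO(mA))}{m^n/n!},
\]
where $m$ is sufficiently divisible. Suppose that $\fa$ pulls back to $\cO(-B)$ under a birational morphism $\pi$ and that $\pi^*A-B$ is nef. Then $\vol(\fa,A)=(\pi^*A-B)^n$.

The next lemma is a quantitative form of the count of sections on a formal neighborhood in \cite{Har68}.

\begin{lem}\label{lem:volume}
Suppose that $\fa$ does not vanish along $Z$. Let $R$ be the divisorial part of the subscheme of $Y$ defined by $\fa$, and assume that $\beta=\mu(R)<\tau_1$. Then
\[
\vol(\fa,A)\le\frac{\delta\,(\mu(f^*A)-\beta)_+^n}{\prod_i(\tau_i-\beta)} .
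\]
In particular, if $\tau_1>0$ then $v\prod\tau_i\le\delta$. Furthermore, if a section of $\cO_X(t)$ vanishes to order exactly $i$ along $Z$, then $t\ge i\tau_1$.
\end{lem}

\begin{proof}
Let $g$ be a section of $\fa^m\otimes\cO(mA)$ vanishing to order exactly $i$ along $Z$. Its derivatives of order $i$ define a non-zero section of $f^*(\Sym^i\Omega_X\otimes\cO(mA))$, and they lie in $\fa^{m-i}$ when $i\le m$. Outside a subset of codimension two in $Y$ we obtain a section of
\[
\Sym^iN^\vee\otimes\cO\big(mf^*A-(m-i)R\big).
\]
On a suitable fixed test curve this bundle has slopes $m(\mu(f^*A)-\beta)-\sum u_j(\tau_j-\beta)$, where $u\in\NN^c$ and $|u|=i$. Apply Lemma \ref{lem:curve} and sum over $u$. Comparison with the integral over the positive orthant gives the inequality. The last two statements come from the case $\fa=\cO_X$, since a bundle with a non-zero section has a non-negative slope.
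\end{proof}

In the other direction we have an analogue of Lech's inequality \cite{Lec60}. Fix a finite morphism $\psi:X\to\PP^n$ with $\psi^*\cO(1)=\cO_X(\ell)$.

\begin{lem}\label{lem:lech}
Let $U\subset H^0(\PP^n,\cO(d))$ be a non-zero subspace of codimension $w$, and let $\fa$ be the base ideal of $\psi^*U$. Then $\vol(\fa,d\ell H)\ge v\ell^n\big(d^n-(n+1)!\,w\big)$.
\end{lem}

\begin{proof}
The left side is the top self-intersection of the moving part of $\psi^*U$. It is therefore $\deg\psi=v\ell^n$ times the corresponding volume on $\PP^n$. The exponents of the initial monomials of $U$ fill all but $w$ lattice points of the $d$-th dilate of the standard simplex. In suitable lattice coordinates this dilate is $\{0\le x_1\le\dots\le x_n\le d\}$. The hyperplanes $x_i\in\mathbb Z$ and $x_i-x_j\in\mathbb Z$ cut it into $d^n$ unimodular simplices, and each lattice point lies in at most $(n+1)!$ of them. So at least $d^n-(n+1)!\,w$ of the simplices have only initial exponents as vertices. Every lattice point in the $m$-th dilate of such a simplex is an initial exponent of $U^m$. Counting these points as $m\to\infty$ proves the lemma.
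\end{proof}

\section{Families with large mobility count}\label{sec:families}

\subsection{The normal sheaf}
General points produce sections of the normal sheaf. This is the starting point of \cite{Per87}; see also \cite[\S1]{CLM26}.

\begin{lem}\label{lem:KS}
Let $\cZ\to T$ be a family of integral $k$-dimensional subvarieties with mobility count $b\ge1$, and let $Z$ be the fiber over a general point $o\in T$. The Kodaira--Spencer map $T_oT\to H^0(Y,N)$ surjects onto the direct sum of the fibers of $N$ at $b$ general points. In particular $\tau_1\ge0$, and every torsion-free quotient $Q$ of $N$ has $h^0(Q)\ge b\rk Q$.
\end{lem}

\begin{proof}
Resolve $\cZ$ and shrink $T$ to obtain a smooth family over a smooth base. Its fiber over $o$ is isomorphic to $Y$ over the complement of a subset of codimension two in $Y$. Since $N$ is reflexive, differentiating the map to $X$ gives sections of $N$. The $b$-fold fiber product dominates $X^b$, so the differential of this map is surjective at a general point. Dividing by the directions tangent to $Z$ gives the assertion.
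\end{proof}

Apply Theorem \ref{thm:sections} to the last Harder--Narasimhan quotient of $N$. If $\tau_1<1$ we get $b\le C\delta$. If $\tau_1\ge1$ we get
\begin{equation}\label{eq:b}
b\le\frac{\delta}{\tau_1^{c}}\Big(\frac{(\tau_1-\kappa_Z/2)_+^n}{n!}+C\tau_1^{n-2}\Big).
\end{equation}
Write $\delta=vt^c$. Lemma \ref{lem:volume} gives $\tau_1\le t$, so in both cases
\begin{equation}\label{eq:crude}
b\le vt^n/n!+Ct^{n-1}.
\end{equation}

\begin{prop}\label{prop:main}
Let $s$ be large and let $\cZ$ be a family of effective $k$-cycles of class $\alpha\preceq s^cH^c$ with $\mc(\cZ)\ge\chi(s)-s^{n-2}$. Let $Z$ be a component of largest degree of a general member, and let $b$ be the mobility count of its family. Write $\delta=v(s^c-\rho)$. Then
\begin{enumerate}
\item $0\le\rho=O(s^{c-2})$ and $\mc(\cZ)\le b+O(\rho s^{k-k/c})$;
\item $[Z]=s^cH^c+O(s^{c-2})$ and $\kappa_Z=\kappa+O(s^{-2})$;
\item $\tau_i=s+O(1/s)$ for all $i$, and $M=v+O(s^{-2})$.
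\end{enumerate}
\end{prop}

\begin{proof}
Let $vt_1^c\ge vt_2^c\ge\cdots$ be the degrees of the components, so that $\sum t_i^c\le s^c$. Summing \eqref{eq:crude} gives $\mc(\cZ)\le s^c(vt_1^k/n!+Ct_1^{k-1})$. Hence $t_1=s-O(1)$ and $\rho=O(s^{c-1})$. By \eqref{eq:crude} again, the other components contribute $O(\rho^{n/c})=O(\rho s^{k-k/c})$ to the mobility count. The class $s^cH^c-[Z]$ is pseudo-effective of degree $v\rho$, so it has norm $O(\rho)$. In particular $\kappa_Z=\kappa+O(\rho/s^c)=\kappa+O(1/s)$.

We now know that $b\ge vs^n/n!-O(s^{n-1})$. This excludes $\tau_1<1$, and then \eqref{eq:b} gives $0\le s-\tau_1=O(1)$. Expanding \eqref{eq:b}, we obtain
\[
b\le P(s)-\frac v{n!}\big(\rho s^k+k(s-\tau_1)s^{n-1}\big)+O(s^{n-2}).
\]
On the other hand $b\ge P(s)-O(s^{n-2})-O(\rho s^{k-k/c})$. Thus $\rho=O(s^{c-2})$ and $s-\tau_1=O(1/s)$. Since $\prod\tau_i\le s^c$, all of the slopes are $s+O(1/s)$.
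\end{proof}

\subsection{The ideal}
Until the end of Section \ref{sec:sheaves}, $Z$ is as in Proposition \ref{prop:main}. Put $I_t=H^0(X,\mathcal I_Z(t))$. By the last statement of Lemma \ref{lem:volume}, $I_t=0$ for $t<s$, and the differential $d:I_t\to H^0(Y,N^\vee(t))$ is injective for $t<2s$.

\begin{prop}\label{prop:ideal}
Let $0\le j\le s/2$.
\begin{enumerate}
\item If the differentials of a subspace $W\subset I_{s+j}$ generate a subsheaf of rank at most $r$ in $N^\vee(s+j)$, then $\dim W\le rP(j)+O(s^{n-2})$.
\item $\dim I_{s+j}=cP(j)+O(s^{n-2})$.
\end{enumerate}
\end{prop}

\begin{proof}
Every subsheaf of $N^\vee(s+j)$ has slopes at most $j+O(1/s)$. Theorem \ref{thm:sections} and \eqref{eq:psibounds} give (1), and with it the upper bound in (2). Next apply Theorem \ref{thm:sections} to $\cO_Y(s+j)$. Only the terms with $|I|\le1$ occur in \eqref{eq:psi}, so
\[
h^0(Y,\cO_Y(s+j))\le P(s+j)-cP(j)+O(s^{n-2}).
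\]
Subtracting this from $h^0(X,\cO_X(s+j))$ gives the lower bound in (2).
\end{proof}

\section{From equations to reflexive sheaves}\label{sec:sheaves}

Proposition \ref{prop:ideal} says that in degrees near $s$ the ideal of $Z$ has the size of a module of rank $c$. In this section we find the corresponding sheaf. We say that a section of a sheaf of rank $c$ \emph{generically cuts out} $Z$ if, at the generic point of $Z$, the sheaf is locally free and the zero scheme of the section is $Z$.

\begin{thrm}\label{thm:sheaf}
There is a bounded family $\mathcal E$ of semistable reflexive sheaves of rank $c$ and slope $0$, depending only on $X$ and $H$, with the following property. For large $s$, every $Z$ as in Proposition \ref{prop:main} is generically cut out by a section of $E(s)$ for some $E\in\mathcal E$.
\end{thrm}

Fix an integer $\Lambda$ with $(c+1)\Lambda^n>c(\Lambda+1)^n$, and set
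\[
\theta=\frac1{2^{n+2}c^2(\Lambda+1)},\qquad j=2\lfloor\theta s/2\rfloor,\qquad W=I_{s+j}.
\]
Note that $j$ is comparable to $s$ and that $(3\Lambda+1)j<s/2$.

\subsection{The construction}
By Proposition \ref{prop:ideal} there are $F_1,\dots,F_c\in I_{s+j/2}$ whose differentials are independent at the generic point of $Z$. They satisfy no non-trivial relation $\sum g_iF_i=0$ with coefficients of degree less than $s$. Indeed, differentiating such a relation shows that the $g_i$ vanish on $Z$, and so they are zero.

For $G\in W$ consider the linear map
\[
H^0(\cO_X(\Lambda j))\oplus H^0(\cO_X(\Lambda j+j/2))^{\oplus c}\to I_{s+(\Lambda+1)j},\qquad(g,g_1,\dots,g_c)\mapsto gG-\sum g_iF_i .
\]
By Proposition \ref{prop:ideal} and the choice of $\Lambda$, the source has larger dimension than the target. Thus $gG=\sum g_iF_i$ for some $g\ne0$. Define
\[
\phi(G)=(g_1/g,\dots,g_c/g),
\]
a rational section of $\cO_X(j/2)^{\oplus c}$. The map $\phi$ is well defined and linear, because a failure of either property would give a relation among the $F_i$ with coefficients of degree less than $(3\Lambda+1)j$. It is injective because $G=\sum\phi_i(G)F_i$.

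Let $\cV$ be the sheaf of rational sections generated by $\phi(W)$. It is torsion-free and globally generated. It contains $\cO_X(j/2)^{\oplus c}$, since $W$ contains the multiples of the $F_i$. The denominators $g$ do not vanish on $Z$, so this inclusion is an equality at the generic point of $Z$. The formula $(\phi_i)\mapsto\sum\phi_iF_i$ defines a morphism
\begin{equation}\label{eq:cosection}
\cV\to\mathcal I_Z(s+j)
\end{equation}
which is surjective at that point.

\begin{lem}\label{lem:quot}
The image of $W$ in any $r$-dimensional quotient of the generic fiber of $\cV$ has dimension at least $rP(j)-O(s^{n-2})$ over $\mathbb C$.
\end{lem}

\begin{proof}
Let $W'\subset W$ be the kernel. The vectors $\phi(W')$ span a space of dimension at most $c-r$ over $\mathbb C(X)$. Their entries are regular at the generic point of $Z$, so the same bound holds after restriction to $Z$. Along $Z$ we have $dG=\sum\phi_i(G)\,dF_i$. Now apply Proposition \ref{prop:ideal} to $W'$ and to $W$.
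\end{proof}

\subsection{The determinant}

\begin{prop}\label{prop:det}
For large $s$, the sheaf $\cV$ is semistable of slope $j$ with respect to $H$.
\end{prop}

\begin{proof}
Write $\cO_X(A)=(\bigwedge^c\cV)^{\vee\vee}$. The image of $\bigwedge^c\cV$ in this line bundle is $\fa\otimes\cO_X(A)$ for an ideal $\fa$ which does not vanish along $Z$. Let $\beta$ be as in Lemma \ref{lem:volume}, and put
\[
a_X=A\cdot H^{n-1}/v,\qquad a_Z=\mu(f^*A).
\]
The normal sheaf controls $a_Z-\beta$. The main point is to show that $\beta$ is very small.

\medskip
\emph{Step 1: First bounds.} We have $A=(cj/2)H+\Delta$ with $\Delta$ effective. The determinant of $c$ general vectors in $\phi(W)$ generates $\cO_X(A)$ at the generic points of $\Delta$, so its polar divisor is $\Delta$. Hence $\Delta$ is contained in the divisor of a product of $c$ denominators. This is a member of $|c\Lambda jH|$ which does not contain $Z$. Since also $\fa\otimes\cO_X(A)$ is globally generated, we find
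\begin{equation}\label{eq:first}
a_X\le c(\Lambda+\tfrac12)j,\qquad 0\le\beta\le a_Z\le c(\Lambda+\tfrac12)j .
\end{equation}
The class of $A$ has norm $O(s)$, so Proposition \ref{prop:main}(2) gives $a_Z=a_X+O(1/s)$. The map \eqref{eq:cosection} induces a generic isomorphism $f^*\cV\to N^\vee(s+j)$. The quotient of $\bigwedge^cf^*\cV$ by its torsion is $\fa\cO_Y\otimes f^*\cO_X(A)$. Taking determinants therefore gives
\begin{equation}\label{eq:detZ}
a_Z-\beta\le c(s+j)-\sum\tau_i=cj+O(1/s).
\end{equation}

\medskip
\emph{Step 2: A lower bound for a volume.} The sections $W$ define a rational map from $X$ to the Grassmannian of $c$-dimensional quotients of $W$. Let $\pi:X'\to X$ be the normalization of its graph and let $\cV'$ be the tautological quotient. Then $\det\cV'=\cO(\pi^*A-B)$, where $\fa\cO_{X'}=\cO(-B)$. Fix an integer $a>0$ such that $aH-K_X/2$ is ample. The $\mathbb Q$-divisor
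\[
L=\tfrac1c(\pi^*A-B)+\pi^*(aH-K_X/2)
\]
is ample on $X'$. We write $H$ for $\pi^*H$ and put
\[
x=\Big(\frac{L^n}{v}\Big)^{1/n},\qquad y=\frac{L\cdot H^{n-1}}v=\frac{a_X}c+a-\frac\kappa2,\qquad j'=j+a-\frac\kappa2 .
\]
The Khovanskii--Teissier inequalities \cite[\S1.6]{Laz04} give
\begin{equation}\label{eq:KT}
vx^i\le L^i\cdot H^{n-i}\le vy^i\qquad(0\le i\le n).
\end{equation}
Since $\cV'$ contains $\cO(j/2)^{\oplus c}$, we have $x\ge j/2$. By \eqref{eq:first}, $y\le(\Lambda+1)j$ for large $s$.

Polarize $X'$ by $L/x$, which has top self-intersection $v$. By \eqref{eq:KT} the slope of $H$ lies between $1$ and $(2\Lambda+2)^{n-1}$. Let $Q$ be the last Harder--Narasimhan quotient of $\cV'$. Then
\[
\mu(Q)-\tfrac12\mu(\pi^*K_X)\le\mu(L)-a\mu(H)\le x-a .
\]
Lemma \ref{lem:quot} and Theorem \ref{thm:sections}, with $e=0$, give
\[
P(j)-O(s^{n-2})\le \frac{h^0(Q)}{\rk Q}\le\frac v{n!}(x-a)^n+O(s^{n-2}).
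\]
We conclude that
\begin{equation}\label{eq:x}
x\ge j'-O(1/s).
\end{equation}

\medskip
\emph{Step 3: The base locus.} Put $z=y-\beta/c$. By \eqref{eq:first} we have $0\le z\le y$ for large $s$. By \eqref{eq:detZ} and \eqref{eq:x},
\begin{equation}\label{eq:z}
z\le j'+O(1/s)\le x+O(1/s).
\end{equation}
We estimate $(L+yH)^n$ in two ways. The choice of $\theta$ ensures that $c\beta\le s/2$. Lemma \ref{lem:volume}, applied to $\fa$ and $A+c(a+y)H-cK_X/2$, gives
\[
(L+yH)^n\le\frac{\delta\,(z+y+O(1/s))^n}{\prod(\tau_i-\beta)}\le v(z+y)^n\Big(1+\frac{2c\beta}s\Big)+O(s^{n-2}).
\]
For a lower bound, expand the power. Keep the exact value of the term linear in $L$ and use \eqref{eq:KT} for the others. This gives
\[
(L+yH)^n\ge v\big((x+y)^n+ny^{n-1}(y-x)\big).
\]
For fixed $y$ the right side is an increasing function of $x\in[0,y]$, with derivative $O(s^{n-1})$. By \eqref{eq:z} we may replace $x$ by $z$ at the cost of $O(s^{n-2})$. Comparing the two estimates, we get
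\[
\beta\Big(\frac ncy^{n-1}-\frac{2c(2y)^n}s\Big)\le O(s^{n-2}).
\]
Since $y\le(\Lambda+1)\theta s$, the factor in parentheses is at least $y^{n-1}/2$. Hence $\beta=O(1/s)$.

It follows that $x\le y=z+O(1/s)$. Now \eqref{eq:x} and \eqref{eq:z} give $y=j'+O(1/s)$, that is, $a_X=cj+O(1/s)$. As $va_X$ is an integer, $a_X=cj$ for large $s$.

\medskip
\emph{Step 4: Semistability.} Apply Lemma \ref{lem:quot} and Theorem \ref{thm:sections} on $(X,H)$ to the last Harder--Narasimhan quotient of $\cV$. Its slope is at least $j-O(1/s)$ and belongs to $\frac1{c!\,v}\mathbb Z$. So it is at least $j$ for large $s$.
\end{proof}

\subsection{Boundedness}

\begin{proof}[Proof of Theorem \ref{thm:sheaf}]
Put $\cG=\cV^{\vee\vee}(-j)$ and $E=\cG^\vee$. These are semistable reflexive sheaves of slope $0$, and \eqref{eq:cosection} is a section of $E(s)$ which generically cuts out $Z$. By Theorem \ref{thm:bounded} it remains to bound $\chi(\cG|_S)$ from below. We use the inequality
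\begin{equation}\label{eq:many}
h^0(\cG(j))\ge\dim W\ge cP(j)-O(s^{n-2}).
\end{equation}
The sheaf $\cG$ is locally free along the general surface $S$. Let $\Gamma\subset S$ be cut out by one more general member of $|\ell H|$. By the Grauert--M\"ulich theorem \cite[Theorem 3.1.2]{HL10}, the slopes of $\cG|_\Gamma$ are $O(1)$. So there is $t_0=O(1)$ such that $H^0(\cG|_\Gamma(-t))=0$ and $H^1(\cG|_\Gamma(t-\ell))=0$ for $t\ge t_0$.

Let $d(t)$ be the dimension of the cokernel of $H^0(\cG|_S(t))\to H^0(\cG|_\Gamma(t))$. Filtering sections along $S$, and then along $\Gamma\subset S$, gives
\[
h^0(\cG(j))\le\sum_{u\in\NN^{n-1}}h^0\big(\cG|_\Gamma(j-\ell|u|)\big)-\sum_{u\in\NN^{n-1}}d(j-\ell|u|).
\]
Since $\cG|_\Gamma$ has degree zero, $h^0(\cG|_\Gamma(t))$ agrees outside a bounded range of $t$ with the $(n-1)$-st backward difference, with step $\ell$, of $c\,h^0(\cO_X(t))$. Inside that range both functions are bounded. So the first sum is $c\chi(j)+O(j^{n-2})$. In the second sum, each $t\le j/2$ with $t\equiv j\pmod\ell$ occurs at least $j^{n-2}/C$ times. Comparing with \eqref{eq:many}, we see that the sum of $d(t)$ over these $t$ is $O(1)$.

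Consequently $d(t_1)=0$ for some $t_1$ with $t_0\le t_1=O(1)$. We finish with Mumford's regularity argument. The bundle $\cG|_\Gamma(t_1)$ is $0$-regular with respect to $\ell H$, so $d(t_1+i\ell)=0$ for all $i\ge0$. The maps
\[
H^1(\cG|_S(t_1))\to H^1(\cG|_S(t_1+\ell))\to H^1(\cG|_S(t_1+2\ell))\to\cdots
\]
are therefore injective, and all of these groups vanish by Serre's theorem. Thus $\chi(\cG|_S(t_1))\ge0$. Since $\cG$ has slope $0$, Riemann--Roch gives $\chi(\cG|_S)\ge-C$.
\end{proof}

\section{Optimal families}\label{sec:proofs}

Let $\cZ$ be as in Theorem \ref{thm:structure}, where $0<\epsilon<1/(c\,(n-2)!)$ will be chosen below. Since $k\le n-2$, Proposition \ref{prop:main} applies. We keep its notation, and $s$ is large throughout.

\subsection{Numerical flatness}
Suppose that $\sigma\in H^0(E(s))$ generically cuts out $Z$. Then $d\sigma$ identifies $N$ with $E(s)$ at the generic point of $Z$. Let $V\subset H^0(X,E(s))$ consist of the sections whose restriction to this point comes from $H^0(Y,N)$.

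\begin{lem}\label{lem:V}
For general $Z$, we can choose $E\in\mathcal E$ and $\sigma$ so that $\dim V\ge cb-O(1)$.
\end{lem}

\begin{proof}
After enlarging $\mathcal E$, we may assume that it is a flat family of semistable reflexive sheaves over a scheme $\mathcal Q$ of finite type. For large $s$ the spaces $H^0(E(s))$ form a vector bundle over $\mathcal Q$. Let $T$ be the base of the family of $Z$. The triples $(Z,E,\sigma)$ in which $\sigma$ generically cuts out $Z$ form a constructible set, and it dominates $T$ by Theorem \ref{thm:sheaf}. After a dominant base change, $(E,\sigma)$ therefore varies algebraically over $T$.

At a general point $o$, the Kodaira--Spencer map has rank at least $cb$ by Lemma \ref{lem:KS}. Its restriction to the tangent space of the fiber of $T\to\mathcal Q$ has rank at least $cb-\dim\mathcal Q$. Along this fiber $E$ is constant. Differentiating the equation $\sigma|_Z=0$ along a tangent vector with Kodaira--Spencer class $\nu$ gives $\dot\sigma|_Z=-d\sigma(\nu)$. So each such $\nu$ comes from an element of $V$.
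\end{proof}

We fix such a pair $(E,\sigma)$.

\begin{lem}\label{lem:flat}
$E$ is a numerically flat vector bundle.
\end{lem}

\begin{proof}
We first show that $c_1(E)\equiv0$. Choose $a=O(1)$ such that $E(a)$ is globally generated. Let $\pi:X'\to X$ be a smooth birational model, isomorphic to $X$ over the locally free locus of $E$, on which $E'=\pi^*E/\text{torsion}$ is locally free. Since $E'(a)$ is globally generated, the classes $\pi_*c_i(E'(a))$ are pseudo-effective of degree at most $c_1(E'(a))^i\cdot\pi^*H^{n-i}\le v(ca)^i$. So the classes $\pi_*c_i(E')$ are bounded.

The bundle $E'(s)$ is globally generated, and $\sigma$ generically cuts out the strict transform of $Z$. By \cite[Theorem 12.1]{Ful98}, every other component of the normal cone to the zero scheme contributes a non-negative class to $c_c(E'(s))$. Hence
\[
[Z]\preceq\pi_*c_c(E'(s))=s^cH^c+s^{c-1}c_1(E)H^{c-1}+O(s^{c-2}).
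\]
By Proposition \ref{prop:main}(2), the class $c_1(E)H^{c-1}$ is within $O(1/s)$ of a pseudo-effective class. It has degree zero, so its norm is $O(1/s)$. Being integral, it vanishes. As $c-1\le n-2$ we get $c_1(E)^2H^{n-2}=0$, and the Hodge index theorem gives $c_1(E)\equiv0$.

Serre vanishing and Riemann--Roch are uniform over $\mathcal E$. Thus
\[
cb-O(1)\le h^0(E(s))=c\chi(s)-\frac{c_2(E)\cdot H^{n-2}}{(n-2)!}s^{n-2}+O(s^{n-3}).
\]
Proposition \ref{prop:main}(1) gives $b\ge\chi(s)-\epsilon s^{n-2}-O(s^{n-2-k/c})$. By the bound on $\epsilon$, the integer $c_2(E)\cdot H^{n-2}$ is less than $1$. We conclude by Theorem \ref{thm:flat}.
\end{proof}

\subsection{Residual components}
Now $h^0(E(s))=c\chi(s)$. If $w$ denotes the codimension of $V$, then Lemma \ref{lem:V} reads
\begin{equation}\label{eq:w}
b\le\chi(s)-w/c+O(1).
\end{equation}

\begin{lem}\label{lem:residual}
There is a constant $\epsilon_1>0$, depending only on $X$ and $H$, such that $w\ge3c\,\epsilon_1\rho s^k$.
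\end{lem}

\begin{proof}
The differential of $\sigma$ is an injection $N\to f^*E(s)$. The target is semistable of slope $s$, because $E$ is numerically flat. So $\tau_i\le s$ for all $i$. The determinant of the injection vanishes on a divisor $R_0$ of slope $\gamma=\sum(s-\tau_i)$. By Lemma \ref{lem:volume}, $s^c-\rho\ge\prod\tau_i\ge s^c(1-\gamma/s)$, and hence $\gamma/s\ge\rho/s^c$.

Put $d=\lfloor s/(4c\ell)\rfloor$. The bundle $E(s-d\ell)$ is globally generated. Choose sections $e_1,\dots,e_c$ of it which form a basis at the images of the generic points of $R_0$. The space
\[
U=\{g\in H^0(\PP^n,\cO(d))\mid(\psi^*g)\,e_i\in V\text{ for all }i\}
\]
has codimension at most $cw$. We claim that
\begin{equation}\label{eq:claim}
(n+1)!\,cw/d^n\ge2\rho/s^c .
\end{equation}
This implies the lemma, since $d$ is comparable to $s$.

If $U=0$ then $cw\ge d^n/n!$ and the claim is clear. Otherwise let $\fa$ be the base ideal of $\psi^*U$. It does not vanish along $Z$, because $I_{d\ell}=0$. At a generic point of $R_0$ the cokernel of $N\to f^*E(s)$ is generated by $c$ elements and is annihilated by $\fa$. So the slope $\beta$ of Lemma \ref{lem:volume} satisfies $\gamma/c\le\beta\le d\ell\le s/(4c)$. In particular $\prod(\tau_i-\beta)\ge s^c(1-2c\beta/s)$. Lemmas \ref{lem:lech} and \ref{lem:volume} give
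\[
1-\frac{(n+1)!\,cw}{d^n}\le\frac{s^c}{\prod(\tau_i-\beta)}\Big(1-\frac\beta{d\ell}\Big)^n\le\frac{1-4c\beta/s}{1-2c\beta/s}\le1-\frac{2c\beta}s\le1-\frac{2\rho}{s^c},
\]
which is \eqref{eq:claim}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Combining Proposition \ref{prop:main}(1), \eqref{eq:w} and Lemma \ref{lem:residual}, we find
\[
\mc(\cZ)\le\chi(s)-2\epsilon_1\rho s^k+O(1).
\]
This proves the upper bound. Choose $\epsilon\le\epsilon_1/v$. Since $v\rho$ is an integer and $k\ge1$, the hypothesis forces $\rho=0$ for large $s$. Thus $Z$ has degree $vs^c$, and the general member of $\cZ$ is $Z$ itself.

The class $c_c(E(s))$ also has degree $vs^c$. Since $E(s-1)$ is globally generated, every component of the normal cone to the zero scheme of $\sigma$ contributes positively to this degree \cite[Theorem 12.1]{Ful98}. Hence the zero scheme is supported on $Z$. It has the expected codimension, so it is Cohen--Macaulay. It is generically reduced, so it equals $Z$.
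\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RR}]
Embed $X$ in $\PP^{\chi(s)-1}$ by $|sH|$. A general linear space of codimension $c<n$ meets $X$ in an irreducible variety which spans it. It is therefore spanned by $\chi(s)-c$ points of $X$. Nearby configurations of points span linear spaces which also meet $X$ properly. This gives the lower bound, and Theorem \ref{thm:structure} gives the upper bound.

If $X$ is simply connected, the bundle in Theorem \ref{thm:structure} is trivial. So the general member of an optimal family lies on $c$ independent members of $|sH|$. General points impose independent conditions on $|sH|$, and thus the mobility count is at most $\chi(s)-c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Pn}]
Consider the effective cycles of codimension $c$ and degree at most $s^c$ which are not integral complete intersections of type $(s,\dots,s)$. They form a constructible subset of a Chow variety, and so are the members of finitely many families. By Theorem \ref{thm:structure}, none of these families passes through $\chi(s)-c$ general points. Exactly $c$ independent forms of degree $s$ vanish at such points, and they meet properly by the preceding proof.
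\end{proof}

\section{Examples}\label{sec:examples}

\begin{exmple}[Irregular varieties]\label{ex:irregular}
The constant term in Theorem \ref{thm:RR} depends on the fundamental group. Suppose that $h^1(\cO_X)>0$. Choose distinct $P_1,\dots,P_c\in\operatorname{Pic}^0(X)$ and general $D_i\in|sH+P_i|$, and let $Z=\bigcap D_i$. The Koszul complex and Kodaira vanishing show that $D_i$ is the only member of $|sH+P_i|$ containing $Z$. So $\chi(s)-1$ general points of $Z$ determine all of the $D_i$, and nearby configurations determine nearby divisors. Thus $\mc((sH)^c)\ge\chi(s)-1>\chi(s)-c$.
\end{exmple}

\begin{exmple}[The threshold]\label{ex:threshold}
Fix a $k$-plane $\Pi\subset\PP^n$ and consider the complete intersections of $c$ hypersurfaces of degree $s\ge2$ containing $\Pi$. The argument for the lower bound in Theorem \ref{thm:RR}, applied to the linear series $|\mathcal I_\Pi(s)|$, shows that they pass through $\chi(s)-\binom{s+k}k-c$ general points. All of them contain $\Pi$ as a component. So Theorem \ref{thm:structure} fails for $\epsilon>1/k!$.
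\end{exmple}

\begin{exmple}[Small degrees and zero-cycles]
By Lagrange interpolation, rational curves of degree $d$ in $\PP^n$ pass through $d+1$ general points. For $d=2^{n-1}$ and $n\ge6$ this exceeds $\binom{n+2}2-(n-1)$. So $s$ must be large in Corollary \ref{cor:Pn}. The hypothesis $c<n$ is needed as well, since for zero-cycles $\mc((sH)^n)=s^nH^n$.
\end{exmple}

Our argument gives no explicit lower bound for $s$, and it uses characteristic $0$, for instance in Lemma \ref{lem:KS}. It also leaves the constant term undetermined when $X$ carries non-trivial numerically flat bundles of rank $c$.

\begin{ques}
Is $\mc((sH)^c)-\chi(X,sH)$ eventually constant on every $X$? If so, how is its value determined by the moduli of numerically flat bundles?
\end{ques}

\end{document}
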